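# Fractional superdiffusion of energy for the disordered harmonic chain perturbed by a momentum conserving noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study an unpinned harmonic chain with independent random masses, in which neighbouring atoms collide elastically at rate $\gamma$. We prove that on the time scale $N^{3/2}$ the energy profile follows the fractional heat equation $\partial_tT=-D|\Delta|^{3/4}T$, and that the equilibrium energy fluctuations converge to the associated Ornstein–Uhlenbeck process. Both limits hold in probability with respect to the masses. The coefficient $D$ is expressed through a one-dimensional diffusion and keeps a trace of Anderson localization. For any non-degenerate disorder it is of order $\gamma$ as $\gamma\to0$, whereas for equal masses it diverges like $\gamma^{-1/2}$.

## 1. Introduction

We are concerned with anomalous heat conduction in a heterogeneous medium. One-dimensional systems that conserve momentum are expected to violate Fourier's law [24], because long sound waves are weakly damped and carry energy far. Random masses act in the opposite direction, since they localize the normal modes. The competition between the two effects has been studied numerically for anharmonic chains [11]. Here we resolve it for the harmonic chain in which the nonlinearity is modelled by a conservative noise.

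For *equal masses* this model is well understood. Basile, Bernardin and Olla [2] showed that a noise conserving energy and momentum gives an infinite Green–Kubo conductivity. Jara, Komorowski and Olla [15] derived the $3/4$-fractional heat equation for the mean energy. Bernardin, Gonçalves and Jara [4] obtained its skew version for the energy correlations of a related model with exchange noise. These two works are the closest to ours.

For *random masses*, the known results concern either the deterministic chain or noises that destroy momentum. Without noise, the modes of frequency $\theta$ are localized on the length $\theta^{-2}$ [22]. The heat current between thermostats then obeys anomalous laws [1, 8], and the thermal energy is frozen on the Euler scale [6]. With a noise that does not conserve momentum, the conductivity is finite [3, 5, 9], and Erignoux and Simon [12] proved that the energy fluctuations are diffusive. We are not aware of a scaling limit, or of a determination of the exponent, in the presence of both disorder and a momentum conserving noise.

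This problem presents three difficulties. (i) The proofs of [4, 15] rely on the Fourier transform, which is no longer available. (ii) The non-gradient method produces local correctors and a finite diffusivity, whereas here energy moves by jumps of macroscopic length. (iii) The masses cannot be replaced by their mean. A wave of frequency $\theta$ is absorbed by the noise at a rate of order $\theta^2$, and is backscattered by the disorder at a rate of the same order. Multiple scattering therefore survives in the limit.

Our starting point is the key observation of [12]. The generator of a noisy harmonic chain preserves quadratic functions, whatever the masses. The corrector that removes the disorder can thus be built inside the space of quadratic functions, with no spectral gap for the noise and no theory of closed forms. We follow this programme with a non-local corrector. Its construction reduces to a symmetric long-range conductance problem, whose conductances are transmission probabilities of a damped random string. We obtain:

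- the hydrodynamic limit of the energy, governed by $|\Delta|^{3/4}$ at every fixed noise intensity (Theorem 2.2);
- the convergence of the equilibrium energy fluctuations (Theorem 2.3);
- a formula for $D$, and bounds showing that disorder reverses its dependence on a weak noise (Definition 2.1 and Theorem 2.4).

Several other ideas are borrowed. The renewal equation for local temperatures was introduced for velocity flips by Lukkarinen [21]. Its stationary form and its expression through transmission coefficients come from the theory of self-consistent reservoirs [7, 10]. The diffusion approximation of transfer matrices and the decorrelation of distinct frequencies are classical for waves in random media [14, 19]. So is the law of the reflection coefficient of an absorbing medium [17, 23]. That stable-like forms homogenize by averaging their kernel is known from [16].

Section 2 defines the model and states the results. Section 3 deduces the two limit theorems from a statement on quadratic functions, Proposition 3.1. Section 4 constructs the corrector and proves that statement, assuming two properties of the conductances. These are established in Sections 5 and 6. Section 7 identifies and estimates the coefficient.

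## 2. The disordered chain perturbed by elastic collisions

### 2.1. Generator of the dynamics

The masses $(m_x)_{x\in\mathbb Z}$ are i.i.d. with values in a compact subset of $(0,\infty)$. Their law and expectation are denoted by $\mathbb P$ and $\mathbb E$. By a choice of time unit we assume $\mathbb Em_0=1$, and we set $\sigma^2=\operatorname{Var}m_0$. The stretches $r_x$ and velocities $v_x$ evolve by
$$\dot r_x=v_x-v_{x-1},\qquad m_x\dot v_x=r_{x+1}-r_x .\tag{2.1}$$
Each bond $x=\{x-1,x\}$ carries an independent Poisson clock of rate $\gamma>0$. When it rings, the two atoms collide elastically: the momentum $2\mu_x(v_x-v_{x-1})$ passes from atom $x$ to atom $x-1$, where $\mu_x=m_{x-1}m_x/(m_{x-1}+m_x)$. Energy and momentum are conserved. For equal masses this is the usual exchange of velocities.

Put $\omega_x=(r_x,\sqrt{m_x}\,v_x)$, so that the energy of site $x$ is $e_x=|\omega_x|^2/2$. Then (2.1) reads $\dot\omega=A\omega$, with $A$ bounded and antisymmetric on $\ell^2=\ell^2(\mathbb Z;\mathbb R^2)$. A collision is the reflection $R_x=I-2u_xu_x^{\top}$, where $u_x$ is the unit vector defined by
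$$u_x\cdot\omega=\sqrt{\mu_x}\,(v_x-v_{x-1}).$$
The generator acts on smooth local functions by
$$\mathcal LF(\omega)=A\omega\cdot\nabla F(\omega)+\gamma\sum_x\big(F(R_x\omega)-F(\omega)\big).$$

The equations are linear, with bounded banded coefficients. Picard iteration therefore gives a unique solution in $\ell^2$ and in the exponentially weighted $\ell^2$ spaces. It is the mean-square limit of the solutions in which only the clocks with $|x|\le n$ ring. We write it $\omega(t)=O_t\omega(0)$.

Let $\Theta$ denote the reversal of all velocities. The random operator $O_t$ is an isometry of $\ell^2$, and reversing the clocks shows that $O_t^\top$ has the law of $\Theta O_t\Theta$. Hence $O_t$ is orthogonal. In particular, the measure $\nu_\beta$ under which all coordinates of $\omega$ are independent $\mathcal N(0,\beta^{-1})$ variables is invariant. We write $E^m$ for the expectation over the initial state and the clocks, at fixed masses.

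### 2.2. Main results

Set
$$a_x=2\gamma\mu_x,\qquad \bar a=\mathbb Ea_0,\qquad \alpha=\frac{\sigma^2}{4\bar a}.$$
The parameter $\alpha$ is the ratio of the backscattering rate to the absorption rate of long waves.

**Definition 2.1.** For $\alpha>0$, let $(n_s)$ be the stationary diffusion on $[0,\infty)$ with generator
$$\mathcal Gf=\alpha\big(n(1+n)f'\big)'-2n(1+n)f' .$$
Its invariant law is exponential with mean $\alpha/2$. Let $n'$ be an independent variable with that law. For $\alpha=0$, set $n_s=n'=0$. We define
$$\bar\tau(s)=E\left[\frac{\exp\big(-\int_0^s(1+2n_r)\,dr\big)}{1+n_s+n'}\right],\qquad \Lambda(\alpha)=\int_0^\infty\frac{\bar\tau(s)}{\sqrt{\pi s}}\,ds,\qquad D=\frac{\Lambda(\alpha)}{2^{3/2}\sqrt{\bar a}} .$$

Let $\mathcal A=D|\Delta|^{3/4}$, the Fourier multiplier $D|\xi|^{3/2}$, and let $S_t=e^{-t\mathcal A}$. Equivalently,
$$\mathcal Af(q)=\mathrm{p.v.}\!\int j(q'-q)\big(f(q)-f(q')\big)dq',\qquad j(q)=\frac{3\Lambda(\alpha)}{16\sqrt{\pi\bar a}}\,|q|^{-5/2}.\tag{2.2}$$
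For a function $\varphi$ on $\mathbb R$ we write $\varphi_x=N\int_{x/N}^{(x+1)/N}\varphi$. The symbols $\|\cdot\|$, $\|\cdot\|_{HS}$ and $\|\cdot\|_{tr}$ denote the operator, Hilbert–Schmidt and trace norms.

The initial law may depend on $N$ and on the masses. We assume that for some constant $K$:

- **(H1)** the matrix $C_N=E^m[\omega(0)\omega(0)^\top]$ satisfies $\|C_N\|\le K$;
- **(H2)** $\operatorname{Var}^m(\omega(0)\cdot M\omega(0))\le K\|M\|_{HS}^2$ for every symmetric $M$ of finite rank;
- **(H3)** there is $T_0\in L^\infty(\mathbb R)$ such that $N^{-1}\sum_x\varphi_xE^me_x(0)\to\int\varphi T_0$ in $\mathbb P$-probability, for all $\varphi\in C_c(\mathbb R)$.

Conditions (H1) and (H2) hold for independent centred coordinates with bounded fourth moments. All three hold for the local Gibbs state with a bounded continuous temperature profile $T_0$.

**Theorem 2.2 (Hydrodynamic limit).** *Under (H1)–(H3), for all $t\ge0$ and $\varphi\in C_c(\mathbb R)$,*
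$$\lim_{N\to\infty}\mathbb E\,E^m\Big|\frac1N\sum_x\varphi_x\,e_x(tN^{3/2})-\int\varphi\,S_tT_0\Big|^2=0 .$$

Starting now from $\nu_\beta$, define the fluctuation field
$$\mathcal Y^N_t(\varphi)=N^{-1/2}\sum_x\varphi_x\big(e_x(tN^{3/2})-\beta^{-1}\big).$$

**Theorem 2.3 (Equilibrium fluctuations).** *For all $t_1,\dots,t_k\ge0$ and $\varphi^1,\dots,\varphi^k\in C_c(\mathbb R)$, in $\mathbb P$-probability,*
$$E^m\exp\Big(i\sum_l\mathcal Y^N_{t_l}(\varphi^l)\Big)\longrightarrow\exp\Big(-\frac1{2\beta^2}\sum_{l,l'}\int\varphi^l\,S_{|t_l-t_{l'}|}\varphi^{l'}\Big).$$

The limit is the stationary solution of $\partial_t\mathcal Y=-\mathcal A\mathcal Y+\beta^{-1}\sqrt{2\mathcal A}\,\dot W$, where $\dot W$ is a space-time white noise.

**Theorem 2.4 (The coefficient).** *We have $\Lambda(0)=1$, and for $\alpha>0$,*
$$(1+\alpha)^{-3/2}\le\Lambda(\alpha)<1,\qquad \Lambda(\alpha)\le2\pi\alpha^{-3/2}.$$

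Thus, up to absolute constants,
$$D\asymp\frac{\bar a}{(\bar a+\sigma^2)^{3/2}},\qquad \bar a=2\gamma\,\mathbb E\mu_0 .$$
For equal masses, $D=2^{-3/2}\gamma^{-1/2}$. If $\sigma>0$, then $D\asymp\gamma$ for small $\gamma$ and $D\asymp\gamma^{-1/2}$ for large $\gamma$.

**Remark.** The convergence with respect to the masses is in probability, and Theorem 2.3 concerns finite-dimensional distributions. We prove neither almost sure convergence nor tightness in path space.

### 2.3. Notations and definitions

Constants $c,C$ may depend on $\gamma$, on the law of the masses and on fixed test functions. They never depend on $N$ or on the realization of the masses. A sequence $h$ is identified with the step function $h(q)=h_{\lfloor Nq\rfloor}$.

*Quadratic functions.* We identify the function $\omega\cdot Q\omega$ with the symmetric operator $Q$. Let $[\varphi]$ be the operator that multiplies $\omega_x$ by $\varphi_x$. Then $\sum_x\varphi_xe_x=\frac12\omega\cdot[\varphi]\omega$ and $\|[\varphi]\|_{HS}^2\le2N\|\varphi\|_2^2$.

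The dynamics acts on quadratic functions through
$$\mathcal P_tQ=E^m[O_t^\top QO_t].$$
This semigroup contracts the three norms above and preserves positivity and the trace. Its generator is the bounded operator
$$\begin{aligned}\mathfrak LQ&=A^\top Q+QA+\gamma\sum_x(R_xQR_x-Q)\\&=B^\top Q+QB+4\gamma\sum_x(u_x\cdot Qu_x)\,u_xu_x^\top,\end{aligned}\tag{2.3}$$
where $B=A-2\gamma\sum_xu_xu_x^\top$.

*The damped chain.* The equation $\dot\omega=B\omega$ reads
$$\dot r_x=v_x-v_{x-1},\qquad m_x\dot v_x=(r+a\dot r)_{x+1}-(r+a\dot r)_x .\tag{2.4}$$
We have $B^\top=\Theta B\Theta$ and $\Theta u_x=-u_x$, and
$$\frac d{dt}|e^{tB}\omega|^2=-4\gamma\sum_x(u_x\cdot e^{tB}\omega)^2 .\tag{2.5}$$

**Lemma 2.5.** *For every $\omega\in\ell^2$, $e^{tB}\omega\to0$ as $t\to\infty$. Hence*
$$4\gamma\int_0^\infty\sum_x(u_x\cdot e^{tB}\omega)^2dt=|\omega|^2 .$$
*The same holds for $B^\top$.*

*Proof.* By (2.5), along any trajectory the sequence $(v_x-v_{x-1})_x$ belongs to $L^2(dt;\ell^2)$. The time derivative of a trajectory is again a trajectory. By (2.4), both its stretches and its velocity differences belong to $L^2(dt;\ell^2)$. Using (2.4) once more, $e^{tB}B^2\omega\in L^2(dt;\ell^2)$. Its norm is non-increasing, so it tends to zero.

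By (2.4), an element of the kernel of $B$ has constant velocities and then constant stretches, so it vanishes. Thus $B^\top$ is injective and $B^2$ has dense range, which concludes the proof. ∎

## 3. Macroscopic behaviour of the energy

Both limit theorems rest on the following result, proved in Section 4.

**Proposition 3.1.** *For all $\varphi\in L^2(\mathbb R)$ and $T>0$,*
$$\lim_{N\to\infty}\ \sup_{t\le T}\ \frac1N\,\mathbb E\big\|\mathcal P_{tN^{3/2}}[\varphi]-[S_t\varphi]\big\|_{HS}^2=0 .$$

The randomness of the clocks is controlled by a bound that is uniform in time.

**Lemma 3.2.** *Let $Q$ be symmetric of finite rank, and let $M$ be bounded and independent of the clocks. Then, at fixed masses and fixed $M$,*
$$\operatorname{Var}\operatorname{tr}(O_t^\top QO_tM)\le2\|M\|^2\|Q\|_{HS}^2 .$$

*Proof.* It suffices to treat finitely many clocks and pass to the limit. Put $Q_s=\mathcal P_sQ$. The process $s\mapsto\operatorname{tr}(O_s^\top Q_{t-s}O_sM)$ is a martingale. The operator $R_xQ_sR_x-Q_s$ has rank at most two. The jump caused by clock $x$ is therefore at most $\sqrt2\,\|M\|\,\|R_xQ_{t-s}R_x-Q_{t-s}\|_{HS}$, and the variance is at most
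$$2\|M\|^2\int_0^t\gamma\sum_x\|R_xQ_sR_x-Q_s\|^2_{HS}\,ds .$$
By (2.3), the integrand equals $-\frac d{ds}\|Q_s\|_{HS}^2$. ∎

### 3.1. Proof of Theorem 2.2

We may assume $\varphi\ge0$. With $O=O_{tN^{3/2}}$, the quantity of interest is $(2N)^{-1}\omega(0)\cdot O^\top[\varphi]O\,\omega(0)$. By (H2), its variance given the clocks is $O(1/N)$. Its mean given the clocks is $(2N)^{-1}\operatorname{tr}(O^\top[\varphi]OC_N)$, which has variance $O(1/N)$ by Lemma 3.2. It remains to study the bounded variable $(2N)^{-1}\operatorname{tr}(QC_N)$, where $Q=\mathcal P_{tN^{3/2}}[\varphi]$.

Let $Q'=[S_t\varphi]$, and let $\Pi$ be the projection on the sites $|x|\le LN$. By Proposition 3.1, in probability,
$$\|\Pi(Q-Q')\Pi\|_{tr}\le(4LN+2)^{1/2}\|Q-Q'\|_{HS}=o(N).$$
The operators $Q$ and $Q'$ are positive and have the same trace $2N\int\varphi$. Hence
$$\operatorname{tr}((I-\Pi)Q)=\operatorname{tr}((I-\Pi)Q')+o(N)\le2N\int_{|q|>L-1}S_t\varphi+o(N).$$
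Every positive operator satisfies $\|Q-\Pi Q\Pi\|_{tr}^2\le4\operatorname{tr}Q\,\operatorname{tr}((I-\Pi)Q)$. Letting $L\to\infty$, we get $\|Q-Q'\|_{tr}=o(N)$ in probability.

By (H1) we may thus replace $Q$ by $Q'$, which leaves $N^{-1}\sum_x(S_t\varphi)_xE^me_x(0)$. Since $E^me_x(0)\le K$, condition (H3) extends to integrable test functions. The limit is $\int T_0\,S_t\varphi=\int\varphi\,S_tT_0$. ∎

### 3.2. Proof of Theorem 2.3

Write $O^l=O_{t_lN^{3/2}}$ and $M=\sum_l(O^l)^\top[\varphi^l]O^l$. Then $\|M\|\le C$, $\|M\|_{HS}^2\le CN$, and
$$\sum_l\mathcal Y^N_{t_l}(\varphi^l)=\frac1{2\sqrt N}\big(\omega(0)\cdot M\omega(0)-\beta^{-1}\operatorname{tr}M\big).$$
Diagonalizing $M$ shows that the characteristic function, given the clocks, equals
$$\exp\big(-\|M\|_{HS}^2/(4\beta^2N)+O(N^{-1/2})\big).$$

For $t_l\le t_{l'}$, the $(l,l')$ term of $\|M\|_{HS}^2$ has the law of $\operatorname{tr}(O_s^\top[\varphi^{l'}]O_s[\varphi^l])$, with $s=(t_{l'}-t_l)N^{3/2}$. Its variance is $O(N)$ by Lemma 3.2. By Proposition 3.1, its mean is $2N\int\varphi^lS_{t_{l'}-t_l}\varphi^{l'}+o(N)$ in $\mathbb P$-probability. The theorem follows. ∎

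## 4. Construction of the corrector

### 4.1. A long-range conductance problem

For $\lambda\ge0$ define
$$c^\lambda_{xy}=4\gamma\int_0^\infty e^{-\lambda t}(u_y\cdot e^{tB}u_x)^2dt,\qquad w^\lambda_{xy}=\int_0^\infty e^{-\lambda t}\big|(e^{tB}u_x)_y\big|^2dt .$$
Set $w^\lambda_x=\sum_yw^\lambda_{xy}$ and $c_{xy}=c^0_{xy}$. Of the energy emitted by a collision at $x$, the fraction $c_{xy}$ is next absorbed at $y$, and $w_x^0$ is the mean duration of the flight.

**Lemma 4.1.** *Let $0<\lambda\le1$.*

1. *$c^\lambda_{xy}=c^\lambda_{yx}$ and $c^\lambda_{x,x+1}\ge c$. Moreover $\sum_yc_{xy}=1$ and $\lambda w_x^\lambda+\sum_yc^\lambda_{xy}=1$.*
2. *$\sum_xw^0_{xy}=1/(2\gamma)$ for every $y$, and $\mathbb Ew_0^0=1/(2\gamma)$.*
3. *$0\le c_{xy}-c^\lambda_{xy}\le\lambda d_{xy}$, for a stationary array $d$ with $\sum_yd_{xy}=w^0_x$.*

*Proof.* Symmetry follows from $B^\top=\Theta B\Theta$. The lower bound follows from $\|B\|\le C$ and $|u_x\cdot u_{x+1}|=\sqrt{\mu_x\mu_{x+1}}/m_x\ge c$. The two identities in (1) come from (2.5) and Lemma 2.5.

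For (2), apply Lemma 2.5 for $B^\top$ to the two basis vectors at site $y$. Translation invariance then gives $\mathbb E\sum_yw^0_{0y}=\mathbb E\sum_xw^0_{x0}=1/(2\gamma)$.

For (3), take $d_{xy}=4\gamma\int_0^\infty t\,(u_y\cdot e^{tB}u_x)^2dt$ and use (2.5). ∎

We need two further properties. The first holds for every realization of the masses.

**Proposition 4.2.** *For all integers $k<l$,*
$$F(k,l):=\sum_{x\le k}\sum_{y\ge l}c_{xy}\le C(l-k)^{-1/2}.$$

For $K>0$, let $\mathcal H_N$ be the set of sequences $h$ such that
$$\sup_x|h_x|\le K,\qquad \sum_x(h_{x+1}-h_x)^2\le KN^{-1/2}.$$
For a function $\Phi$ of two variables, write $\Phi_{xy}=\Phi(x/N,y/N)$.

**Proposition 4.3.** *For every $K$ and every continuous $\Phi$ with compact support in $\{q<q'\}$,*
$$\mathbb E\sup_{h\in\mathcal H_N}\Big|\sqrt N\sum_{x<y}c_{xy}\Phi_{xy}(h_x-h_y)-\frac1{2\gamma}\iint j(q'-q)\,\Phi(q,q')\big(h(q)-h(q')\big)dq\,dq'\Big|\longrightarrow0 .$$

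These are proved in Sections 5 and 6. The uniformity in $h$ is essential, because we will apply the second one to a function of the masses.

### 4.2. The corrector

Fix $f\in C_c^\infty(\mathbb R)$, and put $g=\mathcal Af$ and $\varphi=f+g$. These functions belong to $L^1\cap L^\infty$. Set $\lambda=N^{-3/2}$ and
$$Q=\lambda(\lambda-\mathfrak L)^{-1}[\varphi].$$

**Proposition 4.4.** $\mathbb E\|Q-[f]\|_{HS}^2=o(N)$.

Since $N^{3/2}\mathfrak LQ=-[\mathcal Af]+(Q-[f])$, this statement plays the role of the fluctuation-dissipation decomposition of [12].

*Proof.* **Step 1: the bond temperatures.** Let $U_x=u_x\cdot Qu_x$. By contractivity, $|U_x|\le\|\varphi\|_\infty$ and $\sum_xU_x^2\le C\|Q\|_{HS}^2<\infty$. The map
$$\mathfrak GM=\int_0^\infty e^{-\lambda t}e^{tB^\top}Me^{tB}dt$$
inverts $M\mapsto\lambda M-B^\top M-MB$. Therefore (2.3) gives
$$Q=\lambda\mathfrak G[\varphi]+4\gamma\sum_yU_y\,\mathfrak G(u_yu_y^\top),\qquad I=\lambda\mathfrak GI+4\gamma\sum_y\mathfrak G(u_yu_y^\top).\tag{4.1}$$
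Evaluating the first identity on $u_x$ and using Lemma 4.1(1), we find
$$\lambda w^\lambda_xU_x+\sum_yc^\lambda_{xy}(U_x-U_y)=\lambda\varphi^*_x,\qquad \varphi^*_x:=\sum_yw^\lambda_{xy}\varphi_y .$$
Introduce the form
$$\mathcal E_N(h,h')=\sqrt N\sum_{x<y}c^\lambda_{xy}(h_x-h_y)(h'_x-h'_y).$$
For every square summable $h$,
$$\frac1N\sum_xw^\lambda_xU_xh_x+\mathcal E_N(U,h)=\frac1N\sum_x\varphi_x^*h_x .\tag{4.2}$$
Taking $h=U$ and using Lemma 4.1(2), we obtain $\mathcal E_N(U,U)\le\|\varphi\|_\infty\|\varphi\|_1/(2\gamma)$.

**Step 2: short and very long jumps.** For any site $z$ and integer $n\ge1$, Proposition 4.2 gives
$$\sum_{x\le z<y,\ y-x\le n}(y-x)c_{xy}\le\sum_{i=1}^n\big(F(z-i,z+1)+F(z,z+i)\big)\le C\sqrt n .$$
Also $(f_x-f_y)^2\le(y-x)\sum_{x\le z<y}(f_{z+1}-f_z)^2$ and $\sum_z(f_{z+1}-f_z)^2\le C/N$. Hence, for every $\delta>0$,
$$\sqrt N\sum_{0<y-x\le\delta N}c_{xy}(f_x-f_y)^2\le C\sqrt\delta .\tag{4.3}$$
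Since $f$ has compact support, Proposition 4.2 also gives, for large $L$,
$$\sqrt N\sum_{y-x\ge LN}c_{xy}|f_x-f_y|\le CL^{-1/2}.\tag{4.4}$$

In particular $\mathcal E_N(f,f)\le C$. From now on let $h=U-f$. Then $\mathcal E_N(h,h)\le C$. Since $c^\lambda_{x,x+1}\ge c$, it follows that $h\in\mathcal H_N$ for a deterministic $K$. By (4.2),
$$\frac1N\sum_xw_x^\lambda h_x^2+\mathcal E_N(h,h)=\frac1N\sum_x(\varphi^*_x-w^\lambda_xf_x)h_x-\mathcal E_N(f,h).\tag{4.5}$$
We now show that each of the two terms on the right equals $(2\gamma)^{-1}\int gh$, up to an error that vanishes in $L^1(\mathbb P)$.

**Step 3: the first term.** We have
$$\varphi^*_x-w^\lambda_xf_x-w^0_xg_x=\sum_yw^\lambda_{xy}(\varphi_y-\varphi_x)-(w^0_x-w^\lambda_x)g_x .$$
Summed in absolute value over $x$ and divided by $N$, this has expectation at most
$$\sum_y\mathbb Ew^0_{0y}\,\|\varphi(\cdot+y/N)-\varphi\|_1+\mathbb E(w_0^0-w_0^\lambda)\,\|g\|_1 .$$
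This bound vanishes by dominated convergence.

It remains to consider $N^{-1}\sum_x\tilde w_xg_xh_x$, where $\tilde w_x=w^0_x-1/(2\gamma)$ is stationary, ergodic, integrable and centred. Fix an integer $n$. Since $|h_{x+1}-h_x|\le CN^{-1/4}$, we may replace $g_xh_x$ by $n^{-1}\sum_{i=1}^ng_{x+i}h_{x+i}$, with an error that vanishes in $L^1(\mathbb P)$. The resulting expression has $L^1(\mathbb P)$ norm at most
$$K\|g\|_1\,\mathbb E\Big|\frac1n\sum_{i=1}^n\tilde w_{-i}\Big| .$$
This tends to zero as $n\to\infty$, by the ergodic theorem.

**Step 4: the second term.** Let $\chi$ be a smooth function with values in $[0,1]$, equal to $1$ on $[\delta,L]$ and supported in $[\delta/2,2L]$. Set $\Phi(q,q')=\chi(q'-q)(f(q)-f(q'))$. By (4.3), (4.4) and the Cauchy–Schwarz inequality,
$$\Big|\mathcal E_N(f,h)-\sqrt N\sum_{x<y}c^\lambda_{xy}\Phi_{xy}(h_x-h_y)\Big|\le C(\delta^{1/4}+L^{-1/2})+o(1).$$
The term $o(1)$ accounts for the replacement of $f_x$ by $f(x/N)$.

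By Lemma 4.1(3), replacing $c^\lambda$ by $c$ costs at most $C_\Phi\,\mathbb E\sum_{y\ge\delta N/2}d_{0y}$ in $L^1(\mathbb P)$. This vanishes as $N\to\infty$. Proposition 4.3 then replaces the sum by $(2\gamma)^{-1}\int h\,\mathcal A^\chi f$, where $\mathcal A^\chi$ is the operator (2.2) with kernel $j(q)\chi(|q|)$. Finally, $\mathcal A^\chi f\to g$ in $L^1(\mathbb R)$ as $\delta\to0$ and $L\to\infty$.

Returning to (4.5), we have proved
$$\mathbb E\sum_xw^\lambda_xh_x^2=o(N).\tag{4.6}$$

**Step 5: back to $Q$.** By (4.1),
$$Q-[f]=\lambda\mathfrak G[\varphi]-\lambda(\mathfrak GI)[f]+4\gamma\sum_y\mathfrak G(u_yu_y^\top)\big(U_y-[f]\big).\tag{4.7}$$
Let $\varrho_x(t)$ be the sum of $|e^{tB}\mathbf e|^2$ over the two basis vectors $\mathbf e$ at site $x$. It is unchanged if $B$ is replaced by $B^\top$, it is at most $2$, and it vanishes as $t\to\infty$. We have $\|[\varphi]e^{tB}\|_{HS}^2=\sum_x\varphi_x^2\varrho_x(t)$, and similarly for $e^{tB}[f]$. By Jensen's inequality, the first two terms of (4.7) have mean squared norm at most
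$$CN\int_0^\infty\lambda e^{-\lambda t}\,\mathbb E\varrho_0(t)\,dt=o(N).$$

The last term equals $V^*X$, where $V,X:\ell^2\to L^2(\mathbb R_+\times\mathbb Z)$ are defined by
$$\begin{aligned}(V\omega)(t,y)&=\sqrt{4\gamma}\,e^{-\lambda t/2}\,u_y\cdot e^{tB}\omega,\\ (X\omega)(t,y)&=\sqrt{4\gamma}\,e^{-\lambda t/2}\,u_y\cdot e^{tB}(U_y-[f])\omega .\end{aligned}$$
By Lemma 2.5, $\|V\|\le1$. Moreover,
$$\|X\|_{HS}^2=4\gamma\sum_{y,x}w^\lambda_{yx}(U_y-f_x)^2\le8\gamma\sum_yw_y^\lambda h_y^2+8\gamma\sum_{y,x}w^0_{yx}(f_y-f_x)^2 .$$
The first sum is handled by (4.6). The second has expectation at most $N\sum_x\mathbb Ew^0_{0x}\|f(\cdot+x/N)-f\|_2^2=o(N)$. ∎

### 4.3. Proof of Proposition 3.1

We use the following approximation theorem [13, Chapter 1, Theorem 6.1]. Consider strongly continuous contraction semigroups $P^N_t$ and $P_t$ on Banach spaces $H_N$ and $H$, with generators $G_N$ and $G$. Let $\iota_N:H\to H_N$ be uniformly bounded linear maps. Suppose that for each $f$ in a core of $G$ there are $f_N$ with
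$$\|f_N-\iota_Nf\|\to0,\qquad \|G_Nf_N-\iota_NGf\|\to0 .$$
Then $\|P^N_t\iota_N\varphi-\iota_NP_t\varphi\|\to0$ for every $\varphi\in H$, uniformly for bounded $t$.

Take $H=L^2(\mathbb R)$, $G=-\mathcal A$ and the core $C_c^\infty$. Let $H_N$ be the space of mass-dependent symmetric operators, with squared norm $N^{-1}\mathbb E\|\cdot\|_{HS}^2$. Take $G_N=N^{3/2}\mathfrak L$ and $\iota_N\varphi=[\varphi]$. Proposition 4.4 gives the hypothesis with $f_N=Q$. ∎

## 5. Conductances and transmission

### 5.1. A formula for the conductances

For a frequency $\theta>0$, consider the recursion
$$v_x-v_{x-1}=\frac{i\theta}{1+i\theta a_x}\,\psi_x,\qquad \psi_{x+1}-\psi_x=i\theta m_xv_x .\tag{5.1}$$
It describes the time-harmonic solutions of (2.4), with $\psi$ the stress. The flux $I_x=\operatorname{Re}(\bar v_{x-1}\psi_x)$ satisfies
$$I_{x+1}=\operatorname{Re}(\bar v_x\psi_x)=I_x+b_x|\psi_x|^2,\qquad b_x=\frac{a_x\theta^2}{1+a_x^2\theta^2}.\tag{5.2}$$

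**Lemma 5.1.** *There are non-zero solutions $(v^\pm,\psi^\pm)$ of (5.1) that are square summable at $\pm\infty$. Their Wronskian $\mathcal W=v^-_{x-1}\psi_x^+-v^+_{x-1}\psi^-_x$ is a non-zero constant. For $x<y$,*
$$c_{xy}=\frac1{4\pi\gamma}\int_0^\infty\tau_{xy}(\theta)\,d\theta,\qquad \tau_{xy}=\frac{4\,b_x|\psi^-_x|^2\;b_y|\psi^+_y|^2}{|\mathcal W|^2}.\tag{5.3}$$

*Proof.* Consider the Jacobi operator
$$(\mathsf H_\zeta\psi)_x=\frac{\psi_x-\psi_{x+1}}{m_x}+\frac{\psi_x-\psi_{x-1}}{m_{x-1}}+\frac{\zeta^2}{1+a_x\zeta}\,\psi_x .$$
Equation (5.1) is equivalent to $\mathsf H_{i\theta}\psi=0$. The imaginary part of $\mathsf H_{i\theta}$ is multiplication by $\theta b_x$, which is bounded below by a positive constant depending on $\theta$. Hence $\mathsf H_\zeta$ has a bounded inverse $G_\zeta$, continuous in $\zeta$ near $i\theta$. Also $\operatorname{Im}G_{i\theta}(0,0)\ne0$.

The restrictions of $G_{i\theta}(\cdot,0)$ to the two half-lines therefore extend to the required solutions $\psi^\pm$. Their Wronskian is non-zero because $\mathsf H_{i\theta}$ is injective. Substitution gives
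$$G_{i\theta}(x,y)=G_{i\theta}(y,x)=\frac{\psi_x^-\psi_y^+}{i\theta\mathcal W}\qquad(x\le y).$$

For $\operatorname{Re}\zeta>0$, let $(r,v)$ be the stretches and velocities of $(\zeta-B)^{-1}u_y$. Put $\psi_x=(1+a_x\zeta)r_x-\sqrt{\mu_y}\,\mathbf 1_{x=y}$. By (2.4),
$$\zeta r_x=v_x-v_{x-1},\qquad \zeta m_xv_x=\psi_{x+1}-\psi_x .$$
Thus $\mathsf H_\zeta\psi=-\zeta^2\sqrt{\mu_y}(1+a_y\zeta)^{-1}\delta_y$. For $x\ne y$ and $\zeta$ near $i\theta$, it follows that
$$u_x\cdot(\zeta-B)^{-1}u_y=\sqrt{\mu_x}\,\zeta r_x=-\frac{\zeta^3\sqrt{\mu_x\mu_y}\;G_\zeta(x,y)}{(1+a_x\zeta)(1+a_y\zeta)} .$$
As $\zeta\to i\theta$, the squared modulus tends to $\tau_{xy}/(4\gamma)^2$. The left side is the Laplace transform of the real, square integrable function $t\mapsto u_x\cdot e^{tB}u_y$. Plancherel's theorem gives (5.3). ∎

### 5.2. Proof of Proposition 4.2

By (5.2),
$$I^-_l=\sum_{x<l}b_x|\psi_x^-|^2>0,\qquad -I^+_l=\sum_{y\ge l}b_y|\psi_y^+|^2>0 .$$
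Divide $\mathcal W$ by $\psi_l^-\psi_l^+$ and take the real part. This gives
$$\frac{|\mathcal W|}{|\psi^-_l\psi^+_l|}\ge\frac{I_l^-}{|\psi_l^-|^2}+\frac{|I_l^+|}{|\psi_l^+|^2},$$
so that $|\mathcal W|^2\ge4I^-_l|I^+_l|$. Consequently,
$$\sum_{x\le k}\sum_{y\ge l}\tau_{xy}=\frac{4I^-_{k+1}|I^+_l|}{|\mathcal W|^2}\le\frac{I^-_{k+1}}{I^-_l}.\tag{5.4}$$
We now estimate the growth of $I^-$, and drop the superscript.

*Low frequencies, $\theta\le1$.* Let $n=\lceil2/\theta\rceil$ and $V_z=|v_{z-1}|^2+|\psi_z|^2$. By (5.1), the ratio $V_{z+1}/V_z$ and its inverse are at most $1+C\theta$. Hence $V_z\asymp V_x$ for $x\le z\le x+n$.

Let $\chi_z=n^{-1}\min(z-x,\,x+n-z)_+$. Summation by parts and (5.1) give
$$\theta\sum_z\chi_zm_z|v_z|^2=\Big|\sum_z\psi_z(\chi_z\bar v_z-\chi_{z-1}\bar v_{z-1})\Big|\le C\theta V_x^{1/2}\sum_{z=x}^{x+n}|\psi_z| .$$
Therefore
$$nV_x\le C\sum_z\chi_zV_{z+1}\le CV_x^{1/2}\sum_{z=x}^{x+n}|\psi_z| .$$
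By the Cauchy–Schwarz inequality, $\sum_{z=x}^{x+n}|\psi_z|^2\ge cnV_x$. Since $b_z\ge c\theta^2$ and $V_x\ge I_x$, we conclude that $I_{x+n+1}\ge(1+c\theta)I_x$.

*High frequencies, $\theta\ge1$.* Now $b_z\ge c$. By (5.1) and (5.2),
$$I_x\le|v_x||\psi_x|\le\frac C\theta\big(|\psi_x|^2+|\psi_{x+1}|^2\big)\le\frac C\theta\,(I_{x+2}-I_x).$$

Inserting both estimates in (5.4), we obtain
$$\sum_{x\le k}\sum_{y\ge l}\tau_{xy}(\theta)\le\begin{cases}Ce^{-c\theta^2(l-k)},&\theta\le1,\\ (1+c\theta)^{-\lfloor(l-k-1)/2\rfloor},&\theta\ge1.\end{cases}\tag{5.5}$$
Integration in $\theta$ proves the proposition for $l-k\ge5$. For smaller distances, use $F(k,l)\le F(k-5,l)+5$, which follows from $\sum_yc_{xy}=1$. ∎

## 6. Homogenization of the conductances

By (5.5), jumps of length $N$ are carried by the frequencies $\theta=\kappa/\sqrt N$. At such a frequency the transmission remains random as $N\to\infty$. It becomes deterministic only after integration over $\kappa$.

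### 6.1. The limiting wave equation

Let $Z$ be a two-sided complex Brownian motion with $E|Z_s|^2=|s|$. Consider the linear Stratonovich system
$$d\Psi_1=\tfrac12\Psi_1\,ds+\sqrt\alpha\,\Psi_2\circ d\bar Z,\qquad d\Psi_2=-\tfrac12\Psi_2\,ds+\sqrt\alpha\,\Psi_1\circ dZ .\tag{6.1}$$
Its flow is defined on all of $\mathbb R$ and has determinant one. For every solution, the function $J=|\Psi_1|^2-|\Psi_2|^2$ satisfies
$$J'=|\Psi|^2 .\tag{6.2}$$

There is a non-zero solution $\Psi^-$ with $J^-\ge0$ everywhere. To construct it, take solutions with $J(-n)=0$, normalize them at $0$, and extract a limit.

By (6.2), a solution with $J\ge0$ on a half-line $(-\infty,s]$ is square integrable at $-\infty$. Two such solutions are proportional, because their determinant is constant and integrable. Thus the direction of $\Psi^-(s)$ is a function of the increments of $Z$ before $s$. Since $|J|\le|\Psi|^2$, we also have $J^-(s)=\int_{-\infty}^s|\Psi^-|^2>0$.

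In the same way there is a solution $\Psi^+$ with $J^+\le0$, unique up to a factor, and $J^+(s)=-\int_s^\infty|\Psi^+|^2$. The two solutions are linearly independent. Define
$$\pi(s,s')=\frac{|\Psi^-(s)|^2\,|\Psi^+(s')|^2}{|\det(\Psi^-,\Psi^+)|^2},\qquad \pi_\kappa(q,q')=(\kappa^2\bar a)^2\,\pi(\kappa^2\bar aq,\kappa^2\bar aq').$$
The following identity is proved in Section 7.

**Lemma 6.1.** *For $s_0<s_1$, $\ E\iint_{s<s_0,\,s'>s_1}\pi(s,s')\,ds\,ds'=\bar\tau(s_1-s_0)$.*

### 6.2. Convergence of the waves

Fix $\kappa>0$ and let $\theta=\kappa/\sqrt N$. To a solution of (5.1) we associate
$$\Psi_N(x/N)=\frac1{\sqrt2}\begin{pmatrix}e^{-i\theta x}(\psi_x+v_{x-1})\\ e^{i\theta x}(\psi_x-v_{x-1})\end{pmatrix},$$
interpolated linearly between lattice points. At the lattice points, $|\Psi_{N,1}|^2-|\Psi_{N,2}|^2=2I_x$ and $\det(\Psi^-_N,\Psi^+_N)=\mathcal W$. We normalize the solutions by $|\Psi^\pm_N(0)|=1$, and set
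$$\pi_{N,\kappa}(q,q')=(\kappa^2\bar a)^2\,\frac{|\Psi_N^-(q)|^2\,|\Psi^+_N(q')|^2}{|\mathcal W|^2}.$$

**Lemma 6.2.** *The functions $\Psi_N^\pm$ are tight for the locally uniform topology, and $|\mathcal W|^{-1}$ is tight. For $\kappa\ne\kappa'$, the pair $(\pi_{N,\kappa},\pi_{N,\kappa'})$ converges in law, locally uniformly, to a pair of independent fields distributed as $\pi_\kappa$ and $\pi_{\kappa'}$.*

*Proof.* Put $\xi_x=m_x-1$. Expanding (5.1) in $\theta$ gives $\Psi_N(\frac{x+1}N)=(I+Y_x)\Psi_N(\frac xN)$, with
$$Y_x=\frac{i\theta\xi_x}2\begin{pmatrix}1&-e^{-2i\theta x}\\ e^{2i\theta x}&-1\end{pmatrix}+\frac{\theta^2}2\begin{pmatrix}a_x&\rho_xe^{-2i\theta x}\\ \rho_x'e^{2i\theta x}&-a_x\end{pmatrix}+O(\theta^3).$$
Here $\rho_x=a_x-m_x-\xi_x$ and $\rho'_x=-a_x-m_x-\xi_x$ are bounded functions of $(m_{x-1},m_x)$.

For any real $b\ne0$, the sums of $e^{ibx/\sqrt N}$ over intervals are $O(\sqrt N)$. Let $\theta'=\kappa'/\sqrt N$. By the functional central limit theorem, the partial sums of
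$$N^{-1/2}\xi_x\,\big(1,\ e^{2i\theta x},\ e^{2i\theta'x}\big)$$
converge to $\sigma(W,Z_\kappa,Z_{\kappa'})$. These are independent standard Brownian motions, the first real and the other two complex. The variables in the second matrix are one-dependent, so its partial sums obey the law of large numbers and its off-diagonal entries average to zero. Hence, jointly for the two frequencies, the partial sums of $Y_x$ converge to
$$Y(q)=\frac{i\kappa\sigma}2\begin{pmatrix}W&-\bar Z_\kappa\\ Z_\kappa&-W\end{pmatrix}(q)+\frac{\kappa^2\bar a}2\,\Gamma q,\qquad \Gamma=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.$$

On each interval $[-L,L]$, these partial sums are the sum of a martingale with bounded quadratic variation and an adapted process with bounded total variation. For such driving processes, convergence in law implies convergence in law of the solutions of the linear equations that they drive [20, Theorem 5.4]. The transfer matrices therefore converge to the flow of the Itô equation $d\Psi=dY\,\Psi$. Since $(dY)^2=0$, this is also the Stratonovich equation.

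Now multiply $\Psi$ by $\exp(-i\kappa\sigma W\Gamma/2)$. This changes neither $|\Psi_1|$, nor $|\Psi_2|$, nor any determinant. It removes $W$ from the equation and replaces $dZ_\kappa$ by $e^{i\kappa\sigma W}dZ_\kappa$. In the variable $s=\kappa^2\bar aq$ we obtain (6.1), driven by a rescaling of $\int ie^{i\kappa\sigma W}dZ_\kappa$. Given $W$, the driving processes for $\kappa$ and $\kappa'$ are independent standard Brownian motions. They are thus independent unconditionally.

Finally, extract a subsequence along which the unit vectors $\Psi^\pm_N(0)$ converge jointly with the transfer matrices. The signs of $I^\pm$ pass to the limit. By the uniqueness in Section 6.1, the limiting solutions are multiples of $\Psi^\pm$, up to the multiplication just described. Their determinant is non-zero, and $\pi$ does not depend on the normalization. All assertions follow. ∎

### 6.3. Averaging at a fixed frequency

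Let $\Phi$ be as in Proposition 4.3, with support in $(-L,L)^2$. Define
$$\ell_{N,\kappa}(h)=\sum_{x<y}\tau_{xy}(\kappa/\sqrt N)\,\Phi_{xy}\,(h_x-h_y).$$
Let $\mathcal B_N$ be the set of sequences with $\sup|h|\le K'$ and $\sum_{|x|\le LN}|h_{x+1}-h_x|\le K'N^{1/4}$. By the Cauchy–Schwarz inequality, $\mathcal H_N\subset\mathcal B_N$ for a suitable $K'$.

**Lemma 6.3.** *For every $\kappa>0$, in probability,*
$$\sup_{h\in\mathcal B_N}\Big|\ell_{N,\kappa}(h)-\iint\pi_{N,\kappa}(q,q')\,\Phi(q,q')\big(h(q)-h(q')\big)dq\,dq'\Big|\longrightarrow0 .$$

*Proof.* Let $\eta_x$ be either $a_x-\bar a$ or $a_xe^{2i\theta x}$. The largest partial sum of $\eta$ on $[-LN,LN]$ is $O(\sqrt N)$ in probability. This follows from Doob's inequality, applied separately to even and odd sites, and from the bound on geometric sums.

For a smooth function $p$, summation by parts then gives
$$\sup_{h\in\mathcal B_N}\Big|\frac1N\sum_{|x|\le LN}\eta_x\,p(x/N)\,h_x\Big|=O(N^{-1/4})\quad\text{in probability}.\tag{6.3}$$
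Since $\eta$ and $h$ are bounded, the left side also tends to zero uniformly for $p$ in any compact subset of $C([-L,L])$.

With $\Psi_N$ evaluated at $x/N$, we have
$$Nb_x|\psi_x|^2=\kappa^2\big(a_x+O(N^{-1})\big)\Big(\tfrac12|\Psi_N|^2+\operatorname{Re}\big(e^{2i\theta x}\Psi_{N,1}\bar\Psi_{N,2}\big)\Big).$$
By Lemma 6.2, outside an event of arbitrarily small probability, $\Psi_N^\pm$ stay in a compact set and $|\mathcal W|^{-1}$ is bounded. The sections of $\Phi$ also form a compact set.

Split $\ell_{N,\kappa}(h)$ into the part containing $h_x$ and the part containing $h_y$. In each part, apply (6.3) first in the variable that carries $h$, and then in the other variable with $h\equiv1$. This replaces each factor $Nb|\psi^\pm|^2$ in (5.3) by $\kappa^2\bar a|\Psi_N^\pm|^2/2$. Equicontinuity turns the resulting sum into the stated integral. ∎

### 6.4. Proof of Proposition 4.3

By (5.3), the sum to be studied equals
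$$\frac1{4\pi\gamma}\int_0^\infty\ell_{N,\kappa}(h)\,d\kappa .$$
The support of $\Phi$ is covered by finitely many quadrants $\{q\le q_i,\ q'\ge q_i'\}$ with $q_i<q'_i$. Hence (5.5) gives, for large $N$ and all $h\in\mathcal B_N$,
$$|\ell_{N,\kappa}(h)|\le Ce^{-c\kappa^2}\qquad(\kappa\le\sqrt N).\tag{6.4}$$
It also shows that the range $\kappa\ge\sqrt N$ contributes an exponentially small amount. All the limits below may therefore be integrated in $\kappa$ and in $\mathbb P$.

*Reduction to step functions.* Let $h^\varepsilon$ be the function obtained by averaging $h$ on each cell $[i\varepsilon,(i+1)\varepsilon)$. For large $N$, its values at the points $x/N$ define an element of $\mathcal B_N$. If we substitute $h-h^\varepsilon$ in the integral of Lemma 6.3, the result is bounded by a constant times the modulus of continuity of $\pi_{N,\kappa}\Phi$ at scale $\varepsilon$. Lemmas 6.2 and 6.3 and (6.4) therefore give
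$$\lim_{\varepsilon\to0}\limsup_{N\to\infty}\ \mathbb E\sup_{h\in\mathcal H_N}\int_0^\infty|\ell_{N,\kappa}(h-h^\varepsilon)|\,d\kappa=0 .$$
The same replacement is valid in the integral against $j\Phi$, which is a uniformly continuous function. Only finitely many cells meet $(-L,L)$. By linearity, it is thus enough to treat the case where $h$ is the indicator function of one cell.

*Self-averaging.* For such an $h$ and $\kappa\neq\kappa'$, Lemmas 6.2 and 6.3 show that the bounded variables $\ell_{N,\kappa}(h)$ and $\ell_{N,\kappa'}(h)$ converge in law to independent limits. Their covariance vanishes. Integrating over $\kappa$ and $\kappa'$, we find that in $L^2(\mathbb P)$
$$\frac1{4\pi\gamma}\int_0^\infty\ell_{N,\kappa}(h)\,d\kappa\longrightarrow\iint\Phi(q,q')\big(h(q)-h(q')\big)\,\mathfrak m(dq\,dq'),$$
where $\mathfrak m$ has density $(4\pi\gamma)^{-1}\int_0^\infty E\pi_\kappa\,d\kappa$ on $\{q<q'\}$.

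*Identification of the limit.* By Lemma 6.1, the quadrant $\{q<q_0,\ q'>q_0+d\}$ has $\mathfrak m$-measure
$$\frac1{4\pi\gamma}\int_0^\infty\bar\tau(\kappa^2\bar ad)\,d\kappa=\frac{\Lambda(\alpha)}{8\gamma\sqrt{\pi\bar ad}} .$$
By (2.2), this is also its measure under $(2\gamma)^{-1}j(q'-q)\,dq\,dq'$. Quadrants determine a measure on $\{q<q'\}$, so the two measures coincide. ∎

## 7. The coefficient and end of the proof

### 7.1. Proof of Lemma 6.1

For $\alpha=0$, take $\Psi^-=(e^{s/2},0)$ and $\Psi^+=(0,e^{-s/2})$. The result is then immediate, so assume $\alpha>0$.

The process $n_s=|\Psi_2^-(s)|^2/J^-(s)$ is stationary and adapted to the past increments of $Z$. In Itô form, (6.1) gives
$$d|\Psi_2|^2=\big((\alpha-1)|\Psi_2|^2+\alpha|\Psi_1|^2\big)ds+2\sqrt\alpha\operatorname{Re}(\Psi_1\bar\Psi_2\,dZ).$$
By (6.2), $(\log J^-)'=1+2n$. Therefore, for a real Brownian motion $W$,
$$dn=\big(\alpha(1+2n)-2n(1+n)\big)ds+\sqrt{2\alpha n(1+n)}\,dW .$$
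This equation has generator $\mathcal G$, and it has pathwise uniqueness by the Yamada–Watanabe criterion.

To identify the law of $n_0$, let $p\in C_c^\infty([0,\infty))$ satisfy $\int p(z)e^{-2z/\alpha}dz=0$. Define $f$ by
$$f'(n)=\frac{e^{2n/\alpha}}{\alpha n(1+n)}\int_0^np(z)e^{-2z/\alpha}dz .$$
Then $f'$ is smooth with compact support in $[0,\infty)$, and $\mathcal Gf=p$. Stationarity gives $Ep(n_0)=0$. Hence $n_0$ is exponential with mean $\alpha/2$, and $(n_s)$ is the process of Definition 2.1.

By stationarity we may take $s_0=0$ and write $s_1=s$. Introduce the reflection coefficients $R^-=\Psi_2^-/\Psi_1^-$ and $R^+=\Psi_1^+/\Psi_2^+$, evaluated at $s$. By (6.2), the double integral in the lemma equals
$$\frac{J^-(0)\,|J^+(s)|}{|\det(\Psi^-,\Psi^+)|^2}=e^{-\int_0^s(1+2n_r)dr}\;\frac{(1-|R^-|^2)(1-|R^+|^2)}{|1-R^-R^+|^2}.\tag{7.1}$$

The variable $R^+$ depends only on the increments of $Z$ after $s$. Its law is rotation invariant, because the law of $Z$ is. The law of the flow (6.1) is also invariant under $(\Psi_1,\Psi_2)(s)\mapsto(\Psi_2,\Psi_1)(-s)$. Consequently $n'=|R^+|^2/(1-|R^+|^2)$ has the law of $n_0$, and it is independent of $(n_r)_{r\le s}$.

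Averaging over the phase of $R^+$ replaces the last fraction in (7.1) by
$$\frac{(1-|R^-|^2)(1-|R^+|^2)}{1-|R^-R^+|^2}=\frac1{1+n_s+n'} .$$
Taking expectations gives $\bar\tau(s)$. ∎

This completes the proofs of Theorems 2.2 and 2.3.

### 7.2. Proof of Theorem 2.4

We use repeatedly that $\int_0^\infty(\pi s)^{-1/2}e^{-bs}ds=b^{-1/2}$ for $b>0$.

We have $\bar\tau(s)\le e^{-s}E(1+n_0+n')^{-1}$, with equality when $\alpha=0$. This gives $\Lambda(0)=1$, and $\Lambda(\alpha)<1$ for $\alpha>0$.

Since $En_0=\alpha/2$, Jensen's inequality gives
$$\bar\tau(s)\ge\frac{e^{-(1+\alpha)s}}{1+\alpha},$$
which is the lower bound.

For the last bound, let $f(n)=(1+n)^{-1/2}$. A direct computation gives
$$\mathcal Gf=\Big(n-\frac\alpha2+\frac{\alpha n}{4(1+n)}\Big)f\le\Big(n-\frac\alpha4\Big)f .$$
Hence the process
$$\exp\Big(\big(1+\tfrac\alpha4\big)s-\int_0^s(1+2n_r)\,dr\Big)f(n_s)$$
is a positive supermartingale. Moreover $(1+n+n')^{-1}\le f(n)/(2\sqrt{n'})$, and $Ef(n_0)\le E(n')^{-1/2}=\sqrt{2\pi/\alpha}$. It follows that
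$$\bar\tau(s)\le\frac\pi\alpha\,e^{-(1+\alpha/4)s},\qquad \Lambda(\alpha)\le\frac\pi\alpha\Big(1+\frac\alpha4\Big)^{-1/2}\le2\pi\alpha^{-3/2}.\qquad ∎$$

## References

1. O. Ajanki and F. Huveneers, *Rigorous scaling law for the heat current in disordered harmonic chain*, Comm. Math. Phys. **301** (2011).
2. G. Basile, C. Bernardin and S. Olla, *Thermal conductivity for a momentum conservative model*, Comm. Math. Phys. **287** (2009).
3. C. Bernardin, *Thermal conductivity for a noisy disordered harmonic chain*, J. Stat. Phys. **133** (2008).
4. C. Bernardin, P. Gonçalves and M. Jara, *3/4-fractional superdiffusion in a system of harmonic oscillators perturbed by a conservative noise*, Arch. Ration. Mech. Anal. **220** (2016).
5. C. Bernardin and F. Huveneers, *Small perturbation of a disordered harmonic chain by a noise and an anharmonic potential*, Probab. Theory Related Fields **157** (2013).
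6. C. Bernardin, F. Huveneers and S. Olla, *Hydrodynamic limit for a disordered harmonic chain*, Comm. Math. Phys. **365** (2019).
7. F. Bonetto, J. L. Lebowitz and J. Lukkarinen, *Fourier's law for a harmonic crystal with self-consistent stochastic reservoirs*, J. Stat. Phys. **116** (2004).
8. A. Casher and J. L. Lebowitz, *Heat flow in regular and disordered harmonic chains*, J. Math. Phys. **12** (1971).
9. A. Dhar, V. Kannan and J. L. Lebowitz, *Heat conduction in disordered harmonic lattices with energy conserving noise*, Phys. Rev. E **83** (2011).
10. A. Dhar and D. Roy, *Heat transport in harmonic lattices*, J. Stat. Phys. **125** (2006).
11. A. Dhar and K. Saito, *Heat conduction in the disordered Fermi–Pasta–Ulam chain*, Phys. Rev. E **78** (2008).
12. C. Erignoux and M. Simon, *Equilibrium fluctuations for the disordered harmonic chain perturbed by an energy conserving noise*, arXiv:1402.3617.
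13. S. N. Ethier and T. G. Kurtz, *Markov Processes: Characterization and Convergence*, Wiley, 1986.
14. J.-P. Fouque, J. Garnier, G. Papanicolaou and K. Sølna, *Wave Propagation and Time Reversal in Randomly Layered Media*, Springer, 2007.
15. M. Jara, T. Komorowski and S. Olla, *Superdiffusion of energy in a chain of harmonic oscillators with noise*, Comm. Math. Phys. **339** (2015).
16. M. Kassmann, A. Piatnitski and E. Zhizhina, *Homogenization of Lévy-type operators with oscillating coefficients*, SIAM J. Math. Anal. **51** (2019).
17. W. Kohler and G. Papanicolaou, *Power reflection from a lossy one-dimensional random medium*, SIAM J. Appl. Math. **30** (1976).
18. T. Komorowski, S. Olla and M. Simon, *The hydrodynamic limit for the energy transport in a stochastically perturbed harmonic chain of oscillators*, arXiv:2609.11229 (the diffusive counterpart for a pinned chain with velocity flips).
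19. E. Kritchevski, B. Valkó and B. Virág, *The scaling limit of the critical one-dimensional random Schrödinger operator*, Comm. Math. Phys. **314** (2012).
20. T. G. Kurtz and P. Protter, *Weak limit theorems for stochastic integrals and stochastic differential equations*, Ann. Probab. **19** (1991).
21. J. Lukkarinen, *Thermalization in harmonic particle chains with velocity flips*, J. Stat. Phys. **155** (2014).
22. H. Matsuda and K. Ishii, *Localization of normal modes and energy transport in the disordered harmonic chain*, Prog. Theor. Phys. Suppl. **45** (1970).
23. P. Pradhan and N. Kumar, *Localization of light in coherently amplifying random media*, Phys. Rev. B **50** (1994).
24. H. Spohn, *Nonlinear fluctuating hydrodynamics for anharmonic chains*, J. Stat. Phys. **154** (2014).
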